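\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\intt}{{\rm int\,}}
\newcommand{\vol}{{\rm vol\,}}
\newcommand{\al}{{\alpha}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\emb}{\rightsquigarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}[theorem]{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Volume filling embeddings of ellipsoids]
{Volume filling embeddings of symplectic ellipsoids in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

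\begin{abstract}
McDuff's proof of the Hofer conjecture decides when one $4$-dimensional ellipsoid
embeds symplectically in another. We decide this question in every dimension
when the shortest axis of the domain is small compared with the axes of the target:
if $\sum_{j<n}(6a_1/b_j)^{0.78}\le 1$, then volume is the only obstruction to
embedding $E(a_1,\dots,a_n)$ in $E(b_1,\dots,b_n)$. For ellipsoids, this removes the loss of volume
from Guth's embedding theorem. In dimension six it is enough that
$b_1\ge 2a_1$, $b_2\ge 3a_1$ and $b_3\ge 18a_1$, and the constants $2$ and $3$ are optimal.
We also solve the stabilized embedding problem for $E(a_1,a_2)$ and $E(b_1,b_2)$ when
$a_2/a_1\ge (7+3\sqrt5)/2$ and $1\le b_2/b_1\le 2$.
\end{abstract}

\maketitle

\section{Introduction}

For $a=(a_1,\dots,a_n)\in\R_{>0}^n$ let
$E(a):=\{z\in\C^n:\sum_j\pi|z_j|^2/a_j\le 1\}$, with the standard symplectic form.
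We call the numbers $a_j$ the {\bf axes} of $E(a)$, and the smallest of them its {\bf width}.
Its volume is $a_1\cdots a_n/n!$. Write $X\emb Y$ if every compact subset of $\intt X$ has a
neighborhood that embeds symplectically in $\intt Y$. This relation is transitive, and
$E(a)\emb E(b)$ means that $E(\ka a)$ embeds in $E(b)$ for all $\ka<1$.

Let $\Nn(a)$ list the nonnegative integer combinations of the $a_j$ in nondecreasing order,
with repetitions. Confirming a conjecture of Hofer, McDuff \cite{M} proved that for $n=2$ one has
$E(a)\emb E(b)$ if and only if $\Nn(a)\preccurlyeq\Nn(b)$ term by term; necessity was first
shown by Hutchings \cite{H}. For $n\ge3$ this criterion is false, and no replacement has been
conjectured \cite[\S1]{MS}. Our main result gives the exact answer in every dimension,
under a hypothesis that involves the domain only through its width.
Let $q=0.7878\ldots$ be the solution of $2^{-q}+3^{-q}=1$.

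\begin{thm}\label{thm:main}
Let $n\ge2$, and suppose that $b_1\le\dots\le b_n$ and $w>0$ satisfy
\begin{equation}\label{eq:main}
\sum_{j=1}^{n-1}\Bigl(\frac{6w}{b_j}\Bigr)^{q}\le 1 .
\end{equation}
Let $X$ be a $2n$-dimensional ellipsoid of width at most $w$, or a finite disjoint union of such
ellipsoids. Then $X\emb E(b)$ if and only if $\vol X\le\vol E(b)$.
\end{thm}

Condition \eqref{eq:main} holds if $b_1\ge 6(n-1)^{1.27}w$. On the other hand, by Gromov's nonsqueezing
theorem there is no embedding if the width $a_1$ of the domain exceeds $b_1$. Thus the embedding
problem for ellipsoids is settled outside the range $1\le b_1/a_1<6(n-1)^{1.27}$, whatever the other
$2n-2$ axes may be. In dimension six we can be more precise.

\begin{thm}\label{thm:six}
Let $a_1\le a_2\le a_3$ and $b_1\le b_2\le b_3$. Suppose that, entry by entry,
$$
b\ge(2a_1,3a_1,18a_1)\qquad\mbox{or}\qquad b\ge(3a_1,4a_1,6a_1).
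$$
Then $E(a)\emb E(b)$ if and only if $a_1a_2a_3\le b_1b_2b_3$.
\end{thm}

The constants $2$ and $3$ in the first alternative are optimal. Indeed, Hind--Kerman \cite[\S1]{HK}
proved that the product of a disc of area $1$ with a sufficiently large $4$-ball does not embed in $Y\times\C$
if $Y$ is a $4$-dimensional polydisc with a factor of area less than $2$, or a ball $E(c,c)$ with $c<3$.
So if $b_1<2a_1$ or $b_2<3a_1$, and $S$ is large, there is no $b_3$ for which $E(a_1,S,S)\emb E(b)$.

When the remaining axes are infinite, the same geometry gives sharp results for wider domains.

\begin{thm}\label{thm:stab}
Let $N\ge1$. If
\begin{equation}\label{eq:stab}
\frac{a_1a_2}{a_1+a_2}\le\min\Bigl(\frac{b_1}2,\frac{b_2}3\Bigr),
\end{equation}
then $E(\ka a_1,\ka a_2)\times\C^N$ embeds symplectically in $E(b_1,b_2)\times\C^N$ for all $\ka<1$.
The converse holds if $a_2/a_1\ge(7+3\sqrt5)/2$ and $1\le b_2/b_1\le2$.
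\end{thm}

In dimension four, McDuff's theorem was extended to embeddings of concave into convex toric domains by
Cristofaro-Gardiner \cite{CG}. In higher dimensions, three results are close to Theorem~\ref{thm:main}.
Guth \cite{G} showed that an embedding exists if the width and the volume of the target
both exceed those of the domain by a factor depending on $n$. Theorem~\ref{thm:main} says that
for ellipsoids the volume needs no such factor. Buse--Hind \cite{BH1,BH2} showed that a fixed ellipsoid is filled
by every sufficiently thin ellipsoid of the same volume, where the required thinness depends on the shape of the target.
They work by suspending $4$-dimensional embeddings. Embeddings obtained in that way satisfy
$\Nn(a)\preccurlyeq\Nn(b)$, while ours in general do not. Recently, the preprint \cite{OA} determined
when a disjoint union of balls embeds in a ball of dimension at least six.

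The stabilized problem for a round target was solved by McDuff--Siegel \cite{MS}, whose obstructions
match Hind's folding construction \cite{Hi}. The converse in Theorem~\ref{thm:stab} comes from their work;
our contribution is the embedding. For $1\le b_2/b_1\le 2$, the construction of
Cristofaro-Gardiner--Hind--Siegel \cite[\S3]{CHS} has $b_1b_2/(2b_1+b_2)$ on the right of \eqref{eq:stab}.
This is strictly smaller than our bound except at the two ends of the interval.

Our embeddings are built without holomorphic curve counts or gauge theory.
We first use a plane cubic to fill the target with a bundle of ellipsoids over a punctured torus.
The handle of the torus allows one to move volume around within the fiber. This yields
Corollary~\ref{cor:move}, which exchanges one short and two long axes for two short axes and one long one.
Theorem~\ref{thm:main} follows by iteration. The use of a handle goes back to Guth and Polterovich \cite{G}.
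The way to use it without losing volume is taken from \cite[\S\S2--3]{OA}, and Section~\ref{s:handle} is an
adaptation of that argument from balls to ellipsoids, with full proofs.

\begin{example}
(i) By Corollary~\ref{cor:move}, there are volume filling embeddings
$$
E(1,S,S)\emb E(2,3,S^2/6),\qquad E(1,S,S,S)\emb E(3,4,6,S^3/72)
$$
for $S\ge6$ and $S\ge 12$ respectively. For large $S$ the first of these violates Hofer's condition:
$\Nn(1,S,S)$ has about $S$ terms below $S$, while $\Nn(2,3,S^2/6)$ has about $S^2/12$.

\smallskip\noindent
(ii) By Theorem~\ref{thm:six}, an ellipsoid $E(1,x,y)$ with $1\le x\le y$ fills a $6$-ball whenever $xy\ge216$.
\end{example}

\begin{rmk}
(i) Some condition like \eqref{eq:main} is needed. The $k$th Ekeland--Hofer capacity $c_k$ of an ellipsoid
is the $k$th smallest of the positive multiples of its axes \cite{EH}. Fix $w,b_1,\dots,b_{n-1}$, and suppose that
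for each large $S$ there is $b_n$ with $E(w,S,\dots,S)\emb E(b)$. Then
$kw\le c_k(E(b_1,\dots,b_{n-1}))$ for all $k$, and letting $k\to\infty$ gives $\sum_{j<n}w/b_j\le1$.
Hence $q$ cannot be replaced by an exponent greater than $1$, even if the constant $6$ is increased.

\smallskip\noindent
(ii) We have not been able to decide whether the exponent $1$ can be reached. Nor do we obtain a criterion for
all pairs of ellipsoids. The constant $18$ in Theorem~\ref{thm:six} is not claimed to be optimal.
\end{rmk}

\section{Handles}\label{s:handle}

On $\C^k$ we use the coordinates $p_j=\pi|z_j|^2$ and $\theta_j=\arg z_j/2\pi\in\R/\Z$, and the
primitive $\la_0=\sum p_j\,d\theta_j$ of the standard form $\omega_0$. For $c\in\R^k_{>0}$ put
$Q_c(p):=\sum p_j/c_j$, and let $\Delta:=\{p\in\R^k_{\ge0}:Q_c(p)\le1\}$. The {\bf outer face} of $\Delta$
is $\{Q_c=1\}$. Functions on $\Delta$ are also regarded as functions on $E(c)$.

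Write $p=(p_1,p')$, and let $[0,\ell(p')]$ be the chord of $\Delta$ over $p'$. For a continuous convex function
$g$ on $\Delta$ define
$$
R_1g(p_1,p'):=\min_{0\le t\le\ell(p')-p_1}\max\bigl\{g(t,p'),\,g(t+p_1,p')\bigr\}.
$$
Thus $R_1g(p_1,p')\le v$ if and only if $g\le v$ on some interval of length $p_1$ in the chord.
In other words, $R_1g$ is the nondecreasing rearrangement of $g$ along each chord, and so it has the same integral
and the same maximum as $g$. It is continuous, and it is convex because it arises from a convex function of $(t,p)$ by
minimizing over $t$. If $g$ is nondecreasing in some other variable, so is $R_1g$, since lowering that variable
lowers $g$ and lengthens the chord.

Define $R_2,\dots,R_k$ similarly, and put $R:=R_k\circ\dots\circ R_1$. Then $Rg$ is nondecreasing in every variable.
The operator $R$ preserves order and commutes with adding constants, so it does not increase distances
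in the uniform norm.

\begin{lemma}\label{le:real}
For each continuous convex $g$ and each $\eps>0$, there is a Hamiltonian isotopy with compact support in
$\intt E(c)$ whose time one map $\phi$ satisfies $g\circ\phi\le Rg+\eps$.
\end{lemma}

\begin{proof}
By composing $k$ maps, it suffices to prove this with $R_1$ in place of $R$. For $x\in[0,1]$ put
$g_{p'}(x):=g(x\ell(p'),p')$ and $g^*_{p'}(x):=R_1g(x\ell(p'),p')$. Choose $m\ge2$ so that each
$g^*_{p'}$ varies by less than $\eps/2$ on intervals of length $2/m$.

The nested families $I_1\subset\dots\subset I_m=[0,1]$ of closed intervals with $|I_i|=i/m$ are
parametrized by $s\in[0,1/m]^{m-1}$: the left endpoint of $I_i(s)$ is $s_i+\dots+s_{m-1}$.
The sublevel sets of $g_{p'}$ are nested intervals, so for each $p'$ there is $s$ such that
\begin{equation}\label{eq:nest}
\max_{I_i(s)}g_{p'}<g^*_{p'}(i/m)+\eps/2\qquad\mbox{for all }i.
\end{equation}
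This condition is convex in $s$ and open in $p'$. By a partition of unity it is satisfied by a smooth function $s(p')$.

Let $D$ be the open disc of area $1$. Off a radius it has coordinates $(x,\theta)\in(0,1)^2$, where $x=\pi|z|^2$.
Consider the rectangles
$$
B_i:=[d_i,\tfrac im-d_i]\times[d_i,1-d_i],\qquad 1\le i\le m,
$$
where $d_1>\dots>d_m>0$ are so small that $B_i$ has area greater than $(i-1)/m$.
For $i\ge2$ there is a smooth disc of area $(i-1)/m$ lying strictly between $B_{i-1}$ and $B_i$.
Two nested families of smooth closed discs in $D$ with the same areas differ by a compactly supported
Hamiltonian diffeomorphism. So there is such a diffeomorphism $\tau_0$ taking $\{x\le(i-1)/m\}$ into $B_i$ for
$2\le i\le m$. For $1\le i<m$, cutting off the function $\pm\theta$ gives a Hamiltonian flow $\tau_i^t$,
supported in $\intt B_{i+1}$, that translates $B_i$ by $(t,0)$ for $0\le t\le1/m$. The map
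$$
\phi_s:=\tau_{m-1}^{s_{m-1}}\circ\dots\circ\tau_1^{s_1}\circ\tau_0
$$
then takes $\{x\le(i-1)/m\}$ into $\{x\in I_i(s)\}$ for $2\le i\le m$.

Given $z\in D$, let $i\in\{2,\dots,m\}$ be least with $x(z)\le(i-1)/m$, and put $i=m$ if there is no such index.
Then $x(\phi_s(z))\in I_i(s)$ and $0\le i/m-x(z)\le2/m$. So \eqref{eq:nest} gives
$$
g_{p'}\bigl(x(\phi_{s(p')}(z))\bigr)\le g^*_{p'}(x(z))+\eps .
$$

The maps $\phi_s$ are generated by Hamiltonians $F^s_t$ that depend smoothly on $s$ and have a common compact
support in $D$. On $E(c)$ take the Hamiltonian
$$
\chi(\ell)\,\ell\,F_t^{s(p')}\bigl(z_1/\sqrt\ell\bigr),\qquad \ell=\ell(p'),
$$
where $\chi$ vanishes near $0$, and equals $1$ except on chords so short that $g$ varies by less than $\eps$ along them.
It has compact support in $\intt E(c)$ and its flow preserves $p'$. Where $\chi=1$, the time one map acts on $z_1$ by
the rescaling of $\phi_{s(p')}$. On the other chords the required inequality is automatic.
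\end{proof}

The next lemma is the comparison lemma of \cite[\S2]{OA} for a simplex, and we follow the proof given there.

\begin{lemma}\label{le:comp}
Let $P$ be a continuous concave function on $\Delta$ that has positive mean and is positive on the outer face.
Then there are a smooth function $h$ on $\Delta$ and a Hamiltonian isotopy $\phi_u$, $0\le u\le1$,
with compact support in $\intt E(c)$, such that $h\circ\phi_1<h+P$.
\end{lemma}

\begin{proof}
For $0<r<1$, the map $K\mapsto R(rK-P)$ is a contraction of the complete metric space of continuous convex functions
on $\Delta$. Let $K$ be its fixed point. If $\bar P$ is the mean of $P$, the mean of $K$ is $-\bar P/(1-r)$.
Since $K$ is nondecreasing, $K(0)\le-\bar P/(1-r)$.

We claim that $K_{\max}:=\max K$ is negative when $r$ is close to $1$. Suppose that $K_{\max}\ge0$.
Choose $\tau\in(0,1)$, independent of $r$, with $P>0$ outside $\tau\Delta$. There we have $rK-P<K_{\max}$.
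On $\tau\Delta$, convexity gives $K\le\tau K_{\max}+(1-\tau)K(0)$, so that
$$
rK-P\le K_{\max}-\frac{r(1-\tau)\bar P}{1-r}+\max|P|<K_{\max}
$$
for $r$ close to $1$. This is impossible, since $rK-P$ and $K=R(rK-P)$ have the same maximum.

For such $r$ we have $K\le rK-d$ for some $d>0$. Hence $g:=K-P$ satisfies $Rg\le K-d=g+P-d$.
Apply Lemma~\ref{le:real} with $\eps=d/2$, and let $h$ be a smooth function with $|h-g|<d/4$.
\end{proof}

Now let $\Sigma$ be an oriented surface. A smooth family $\Gamma=(\Gamma_p)_{p\in\Delta}$ of $1$-forms on $\Sigma$
defines a $1$-form on $\Sigma\times E(c)$. We write $d_\Sigma$ for the differential with $p$ held fixed.
Two facts will be used repeatedly.

\smallskip\noindent
(F1) The form $d(\la_0+\Gamma)=d_\Sigma\Gamma+\sum_jdp_j\wedge(d\theta_j+\partial\Gamma/\partial p_j)$ has top power
$(k+1)\,d_\Sigma\Gamma\wedge\omega_0^k$. So it is symplectic if $d_\Sigma\Gamma>0$, and then its volume is
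$\int_\Delta\bigl(\int_\Sigma d\Gamma_p\bigr)dp$.

\smallskip\noindent
(F2) If $v$ is a smooth function on $\Sigma\times\Delta$, the rotation
$\theta_j\mapsto\theta_j+\partial v/\partial p_j$ pulls $\la_0+\Gamma$ back to $\la_0+\Gamma+d_\Sigma v$ plus an exact form.

\begin{prop}\label{prop:handle}
Let $\Sigma$ be a compact connected oriented surface of positive genus with nonempty boundary, let $\al$ be a $1$-form
on $\Sigma$ with $d\al>0$, and let $H$ be a positive affine function on $\Delta$. Give $M:=\Sigma\times E(c)$
the form $d(\la_0+H\al)$. Suppose that $a^1,\dots,a^m\in\R_{>0}^{k+1}$ satisfy
$$
a^i_j\le c_j\quad(1\le j\le k),\qquad \sum_i\vol E(a^i)<\vol M.
$$
Then $\bigsqcup_i\intt E(a^i)$ embeds symplectically in $M$.
\end{prop}

\begin{proof}
Rescale $H$ and $\al$ so that $\int_\Sigma d\al=1$; then $\vol M=\int_\Delta H$. The functions
$$
G_i(p):=a^i_{k+1}\max\Bigl(0,\,1-\sum_{j\le k}p_j/a^i_j\Bigr)
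$$
are convex, vanish on the outer face, and satisfy $\int_\Delta G_i=\vol E(a^i)$.
So for some $\ka\in(0,1)$ Lemma~\ref{le:comp} applies to $P:=\ka H-\sum G_i$. Let $h$ and $\phi_u$ be as in that lemma.
Let $(u,t)$ run along the two segments from $(0,0)$ to $(1,0)$ and from $(1,0)$ to $(1,1)$.
Since $P\le\ka H$ and $H>0$, we have $th\circ\phi_u<th+\ka H$ all along this path. Put
$$
W_{u,t}:=\bigl\{(y,\theta,\zeta)\in\R\times\R/\Z\times E(c):\
th(\phi_u(\zeta))\le y\le(th+\ka H)(\zeta)\bigr\},
$$
with the form $d(y\,d\theta+\la_0)$.

\medskip\noindent{\bf Step 1.} {\it $W_{1,1}$ embeds symplectically in $M$.}

Choose a nonseparating annulus $A\subset\intt\Sigma$ of area $\ka$, with coordinates
$(s,\theta)\in[0,1]\times\R/\Z$ in which $d\al=\ka\,ds\wedge d\theta$. Since $A$ does not separate,
every closed $1$-form on $A$ extends to a closed $1$-form with compact support in $\intt\Sigma$.
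Let $\beta_0$ and $\beta_1$ be such extensions of $\al-\ka s\,d\theta$ and $d\theta$, and put
$$
\Gamma^t:=H(\al-\beta_0)+th\beta_1 .
$$
Then $d_\Sigma\Gamma^t=H\,d\al>0$, and $\Gamma^t=(th+s\ka H)\,d\theta$ on $A$.

Choose a function $Y(s,\zeta)$ on $[0,1]\times E(c)$ with $\partial_sY>0$ such that
$$
Y(s,\zeta)=\begin{cases}(th+s\ka H)(\phi_u(\zeta))&\mbox{for $s$ near $0$},\\
(th+s\ka H)(\zeta)&\mbox{for $s$ near $1$, and for $\zeta$ near $\partial E(c)$}.\end{cases}
$$
This is possible because $th\circ\phi_u<th+\ka H$ and $\phi_u$ is the identity near $\partial E(c)$.
The conditions on $Y$ are convex, so we may choose it smoothly along the path, starting from $Y=s\ka H$.
Fix $\chi:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$, and define a diffeomorphism
$\Psi:A\times E(c)\to W_{u,t}$ by
$$
\Psi(s,\theta,z):=(Y(s,\zeta),\theta,\zeta),\qquad\zeta=\phi_{u\chi(s)}^{-1}(z).
$$
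Write $(\phi_u^{-1})^*\la_0=\la_0+df_u$, where $f_u$ has compact support in $\intt E(c)$. Then
$$
\Lambda_{u,t}:=\Psi^*(y\,d\theta+\la_0)-d\bigl(\chi(s)f_u\bigr)
$$
agrees with $\la_0+\Gamma^t$ near the whole boundary of $A\times E(c)$. Extend it by $\la_0+\Gamma^t$ to the rest of $M$.
By (F1), $d\Lambda_{u,t}$ is symplectic, and $\Lambda_{0,0}=\la_0+H(\al-\beta_0)$.

Preceding this family by the linear path from $\la_0+H\al$ to $\Lambda_{0,0}$, we obtain a piecewise smooth path $\Lambda$
of primitives of symplectic forms. Define the Moser vector field $Z$ by $\iota_Zd\Lambda=-\dot\Lambda$.
It vanishes near $\partial\Sigma\times E(c)$. Near $\Sigma\times\partial E(c)$ each $\Lambda$ has the form
$\la_0+\Gamma$, so there $dp_j(Z)=-\dot\Lambda(\partial_{\theta_j})=0$ for $1\le j\le k$.
Thus $Z$ is tangent to $\partial M$, and its flow identifies $M$ with $(M,d\Lambda_{1,1})$. The latter contains $W_{1,1}$.

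\medskip\noindent{\bf Step 2.} {\it The ellipsoids embed disjointly in $W_{1,1}$.}

For some $\eps>0$ we have $h\circ\phi_1<h+P-\eps$. Since $h+P+\sum G_i=h+\ka H$, there are smooth functions
$h_1,\dots,h_m$ on $\Delta$ with
$$
h+P-\eps<h_1,\qquad h_i+G_i<h_{i+1}\ \ (i<m),\qquad h_m+G_m<h+\ka H.
$$
The sets $\{h_i<y<h_i+G_i,\ 0<\theta<1\}$ are disjoint and lie in $W_{1,1}$.
Fix $i$ and write $a^i=(a',L)$ with $a'\in\R^k$. The substitution $y=h_i+sG_i$ identifies the $i$th set with
$(0,1)^2\times\intt E(a')$, with primitive
$$
\la_0+h_i\,d\theta+(1-Q_{a'})Ls\,d\theta .
$$
Identify the square, with its form $L\,ds\wedge d\theta$, with the open disc of area $L$. Let $\xi$ be the complex coordinate
on this disc and $\la_\xi$ its standard primitive. Both $d\theta$ and $Ls\,d\theta-\la_\xi$ are exact on the disc.
So by (F2) we may replace the primitive by $\la_0+(1-Q_{a'})\la_\xi$. This is the pullback of the standard primitive under
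the diffeomorphism $(\xi,\zeta)\mapsto(\zeta,\sqrt{1-Q_{a'}}\,\xi)$ onto $\intt E(a^i)$.
\end{proof}

\section{Cubics}\label{s:cubic}

We next fill an ellipsoid with manifolds $M$ of the kind considered in Proposition~\ref{prop:handle}.
That a disc bundle over a curve can carry all the volume is the theme of Biran \cite{B} and Opshtein \cite{Op}.
We obtain the version we need by modifying a K\"ahler potential, in the spirit of Witt Nystr\"om \cite{WN}.

An embedding between manifolds with chosen primitives is called {\bf exact} if it pulls one primitive back to the other
plus an exact form. Normalize $d^c$ by $d^c\log|z|^2=d\theta$. Recall that $dd^c\log(e^u+e^v)$ is at least the average of
$dd^cu$ and $dd^cv$ with weights proportional to $e^u$ and $e^v$.

Fix $b_1\ge2$ and $b_2\ge3$. The function
$$
\psi:=\log\bigl((1+|z_1|^2)^{b_1}+(1+|z_2|^2)^{b_2}\bigr)
$$
on $\C^2$ is positive, proper and strictly plurisubharmonic, and
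$$
d^c\psi=m_1\,d\theta_1+m_2\,d\theta_2,\qquad m_j=b_je^{-\psi}|z_j|^2(1+|z_j|^2)^{b_j-1}.
$$
Let $\Xi$ be the smooth map that preserves the angles $\theta_j$ and satisfies $p_j\circ\Xi=m_j$.
Then $\Xi^*\la_0=d^c\psi$. The map $\Xi$ is injective because $\psi$ is strictly convex in the variables
$\log|z_j|^2$, both on $(\C^*)^2$ and on the two axes. Since $m_1/b_1+m_2/b_2<1$, it embeds $\C^2$ in $\intt E(b_1,b_2)$.

\begin{lemma}\label{le:cubic}
Let $f$ be a linear combination of $1,\ z_1z_2,\ z_1^2,\ z_2^3$. Let $\Sigma\subset\{f=0\}$ be a compact subsurface
along which $df\ne0$, and put $\al:=d^c\psi|_\Sigma$. For $0<\ka<1<\nu$ there is an exact embedding
$$
\iota:\bigl(\Sigma\times E(\ka),\ \la_0+(1-x)\al\bigr)\to\bigl(\intt E(\nu b_1,\nu b_2),\ \la_0\bigr),
$$
where $x=\pi|\zeta|^2$ on the disc $E(\ka)\subset\C$. If $f$ and the embedding of $\Sigma$ vary smoothly with a parameter
in a compact interval, then $\iota$ can be chosen to do so too.
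\end{lemma}

\begin{proof}
For $\delta>0$ the function $\psi_\delta:=\log(e^\psi+|f|^2/\delta^2)$ is strictly plurisubharmonic, and
$$
d^c\psi_\delta=(1-T)\,d^c\psi+T\,\frac{d\arg f}{2\pi},\qquad T:=\frac{|f|^2}{\delta^2e^\psi+|f|^2}.
$$
Near $\Sigma$ choose real vector fields $V_1,V_2$ with $df(V_1)=1$ and $df(V_2)=i$. For $\sigma\in\{f=0\}$ near $\Sigma$ and small
$\xi\in\C$, let $\Theta(\sigma,\xi)$ be the image of $\sigma$ under the time one flow of
$({\rm Re}\,\xi)V_1+({\rm Im}\,\xi)V_2$. This is a tubular neighborhood with $f\circ\Theta=\xi$. For small $\delta$ the formula
$$
e_\delta(\sigma,\zeta):=\Theta\Bigl(\sigma,\ \delta\zeta\sqrt{\pi e^{\psi(\sigma)}/(1-x)}\Bigr)
$$
defines an embedding of a fixed compact neighborhood of $\Sigma\times E(\ka)$. We have $\arg(f\circ e_\delta)=\arg\zeta$ and
$$
T\circ e_\delta=\frac{x\,e^{\psi(\sigma)}}{(1-x)e^{\psi\circ e_\delta}+x\,e^{\psi(\sigma)}} .
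$$
As $\delta\to0$, the map $e_\delta$ tends to $(\sigma,\zeta)\mapsto\sigma$ and $(T\circ e_\delta)/x$ tends to $1$, both in $C^\infty$.
Hence $e_\delta^*d^c\psi_\delta\to\la_0+(1-x)\al$ in $C^\infty$. For small $\delta$ the linear path between these two primitives
has a small Moser vector field, whose flow is therefore defined on $\Sigma\times E(\ka)$ up to time one.
This gives an exact embedding of $\Sigma\times E(\ka)$ in $(\C^2,d^c\psi_\delta)$. Fix such a $\delta$.

Since $b_1\ge2$ and $b_2\ge3$, we have $|z_1|^4\le e^\psi$ and $|z_2|^6\le e^\psi$, whence also $|z_1z_2|^2\le e^\psi$.
So $\psi_\delta-\psi$ is bounded. For a large constant $C$, the regularized maximum $\tilde\psi$ of $\psi_\delta+C$ and $\nu\psi$
is a smooth strictly plurisubharmonic function that equals $\psi_\delta+C$ near the image of our embedding and equals
$\nu\psi$ outside a compact set. Moser's argument for the linear path from $d^c\tilde\psi$ to $\nu d^c\psi$ has compact support,
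and gives an exact diffeomorphism $(\C^2,d^c\tilde\psi)\to(\C^2,\nu d^c\psi)$. Finally compose with $\sqrt\nu\,\Xi$.

In a compact family, choose $V_1,V_2$ smoothly in the parameter, and $\delta,C$ independently of it.
\end{proof}

In the next result the axes need not be listed in increasing order.

\begin{prop}\label{prop:step}
Let $n\ge2$ and $b\in\R^n_{>0}$. Let $X$ be a finite disjoint union of ellipsoids $E(a)$, each of which satisfies
$$
a_1\le\min(b_1/2,\,b_2/3),\qquad a_j\le b_{j+1}\quad(2\le j\le n-1).
$$
If $\vol X\le\vol E(b)$, then $X\emb E(b)$.
\end{prop}

\begin{proof}
Scale so that $\min(b_1/2,b_2/3)=1$. The curve $z_1^2=z_2^3+1$ is smooth, of genus one, with one puncture.
Near the puncture there is a coordinate $t\to\infty$ with $z_1\sim t^3$ and $z_2\sim t^2$. Hence on the curve
$$
\psi=\max(3b_1,2b_2)\log|t|^2+O(1)=b_1b_2\log|t|^2+O(1).
$$
By Stokes' theorem, the $dd^c\psi$-area of the compact part $\Sigma$ bounded by $\{|t|=\rho\}$ is the derivative, with respect to
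$\log\rho^2$, of the mean of $\psi$ on this circle. This area increases with $\rho$, and so tends to $b_1b_2$.

For large $\rho$, take $\iota$ as in Lemma~\ref{le:cubic}, and write $\iota^*\la_0=\la_0+(1-x)\al+dv$.
We now suspend $\iota$; compare \cite{BH1}. Put $c:=(1,b_3,\dots,b_n)$. For a point $(\sigma,\xi,z_3,\dots,z_n)$ of
$M:=\Sigma\times E(\ka c)$ set
$$
r:=1-\sum_{j\ge3}\pi|z_j|^2/b_j,\qquad\zeta:=\xi/\sqrt r .
$$
Then $r\ge1-\ka$ and $\pi|\xi|^2\le\ka-1+r\le\ka r$, so $\zeta\in E(\ka)$. The map that sends this point to
$$
\Bigl(\sqrt r\,\iota(\sigma,\zeta),\ e^{2\pi iv(\sigma,\zeta)/b_3}z_3,\ \dots,\ e^{2\pi iv(\sigma,\zeta)/b_n}z_n\Bigr)
$$
is injective and has image in $\intt E(\nu b)$. It pulls $\la_0$ back to
$$
r\,\iota^*\la_0+\sum_{j\ge3}p_j\,d\theta_j+(1-r)\,dv=\la_0+(1-Q_c)\al+dv,
$$
where on the right $\la_0$ is the standard primitive on $E(\ka c)$. So it is a symplectic embedding of $M$, equipped with
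the form of Proposition~\ref{prop:handle} for $H=1-Q_c$.

By (F1), $\vol M\to b_1b_2\cdots b_n/n!$ as $\rho\to\infty$ and $\ka\to1$. Given $\ka_0<1$, choose $\rho$ and $\ka\ge\ka_0$
so that $\vol M>\ka_0^n\vol X$. By Proposition~\ref{prop:handle} the ellipsoids $\intt E(\ka_0a)$ embed disjointly
in $M$, and hence in $\intt E(\nu b)$. As $\ka_0<1<\nu$ are arbitrary, the result follows by rescaling.
\end{proof}

\begin{cor}\label{cor:move}
Let $u,y,z$ be three of the axes of an ellipsoid $E$, and suppose that $y\ge6u$. Let $E'$ be the ellipsoid of the same volume
obtained by replacing them with $2u,\ 3u,\ yz/(6u)$. Then $E\emb E'$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:step} with $a=(u,z,\dots,y)$ and $b=(2u,3u,yz/(6u),\dots)$, where the dots stand for the unchanged axes.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:six}}

In both theorems the volume inequality is clearly necessary. To see that it is sufficient we iterate Corollary~\ref{cor:move}.
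The exponent $q$ enters through the identity $u^{-q}=(2u)^{-q}+(3u)^{-q}$.

\begin{lemma}\label{le:iter}
Let $b_1\le\dots\le b_n$ and $w$ satisfy \eqref{eq:main}, and let $E(a)$ have width at most $w$. Then
$E(a)\emb E(a')$ for some ellipsoid $E(a')$ of the same volume with
$$
a'_j\le b_j\quad(1\le j\le n-2),\qquad a'_{n-1}\le b_{n-1}/6 .
$$
\end{lemma}

\begin{proof}
We modify the ellipsoid in stages $j=1,\dots,n-1$. At stage $j$ its axes are divided into three groups:
\begin{itemize}
\item {\it finished} axes $a'_1,\dots,a'_{j-1}$, with $a'_i\le b_i$;
\item {\it active} axes $u$, each at most $b_j$, with
\begin{equation}\label{eq:active}
\sum_{u\ {\rm active}}u^{-q}\ \ge\ \sum_{i=j}^{n-1}(6/b_i)^q;
\end{equation}
\item {\it waiting} axes, of which there is at least one.
\end{itemize}
To start stage $1$, make a shortest axis active and the others waiting. This is allowed by \eqref{eq:main}.

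During stage $j$, as long as there are an active axis $u\le b_j/6$ and two waiting axes $y,z>b_j$, apply
Corollary~\ref{cor:move}. Declare $2u$ and $3u$ active and $yz/(6u)$ waiting. This preserves the three conditions and
lowers the number of waiting axes. So we arrive at one of two cases.

\medskip\noindent{\bf Case (i)} {\it Some active axis $u$ is at most $b_j/6$, and at most one waiting axis exceeds $b_j$.}

Put $a'_{n-1}:=u$ and let $a'_n$ be a largest waiting axis. The other $n-1-j$ unfinished axes are at most $b_j$, and we take
them as $a'_j,\dots,a'_{n-2}$. This proves the lemma.

\medskip\noindent{\bf Case (ii)} {\it Every active axis exceeds $b_j/6$.}

By \eqref{eq:active} there is an active axis $u$. If $j=n-1$ it is the only one, and then \eqref{eq:active} gives $u\le b_j/6$,
a contradiction. So $j<n-1$. Declare $a'_j:=u$ finished. Since $u^{-q}<(6/b_j)^q$, the remaining active axes satisfy
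\eqref{eq:active} for $j+1$, and we pass to the next stage.

\medskip
Thus Case (i) occurs at stage $n-1$ at the latest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Replace each component $E(a)$ of $X$ by the ellipsoid $E(a')$ of Lemma~\ref{le:iter}. List its axes, and those of the target, as
$$
(a'_{n-1},a'_1,\dots,a'_{n-2},a'_n)\qquad\mbox{and}\qquad(b_{n-1},b_n,b_1,\dots,b_{n-2}).
$$
Since $b_{n-1}/6\le\min(b_{n-1}/2,b_n/3)$ and the total volume is unchanged, Proposition~\ref{prop:step} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:six}]
Scale so that $a_1=1$, and assume that $a_2a_3\le b_1b_2b_3$. Suppose that $E(c)$ has the same volume as $E(b)$ and that
\begin{equation}\label{eq:c}
c_1\ge2,\qquad c_2\ge3,\qquad c_3\ge c_1c_2 .
\end{equation}
Then $a_2^2\le a_2a_3\le c_1c_2c_3\le c_3^2$, so $E(a)\emb E(c)$ by Proposition~\ref{prop:step}.
It remains to find such a $c$ with $E(c)\emb E(b)$.

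If $b\ge(3,4,6)$, take $c=(2,b_1,b_2b_3/2)$. If $b\ge(2,6,9)$, take $c=(b_1,3,b_2b_3/3)$.
In both cases \eqref{eq:c} holds because $b_2\ge b_1$. Also $\min(b_2/2,b_3/3)$ is at least $2$ in the first case and at least $3$ in
the second. So Proposition~\ref{prop:step} gives $E(c)\emb E(b_2,b_3,b_1)$.

If neither case applies, then $b\ge(2,3,18)$ and $b_2<6$, and either $b_1<3$ or $b_2<4$.
Hence $b_1b_2<18\le b_3$, and we can take $c=b$.
\end{proof}

\section{Proof of Theorem \ref{thm:stab}}

We deal with the converse first. Put $\tau:=a_1a_2/(a_1+a_2)$, and assume that $a_2/a_1\ge(7+3\sqrt5)/2$.
Suppose that $E(a_1,a_2)\times\C^N$ embeds in $Y\times\C^N$. By \cite[Theorems~A and~E]{MS}, one then has $\tau\le c/3$ if $Y=E(c,c)$,
and $\tau\le c/2$ if $Y$ is the product of two spheres of area $c$.
If $1\le b_2/b_1\le2$, then $E(b_1,b_2)$ lies in both $E(b_2,b_2)$ and $E(b_1,2b_1)$. The latter embeds in the product of two discs
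of area $c$ for every $c>b_1$, by \cite{FM}. Applying these facts to $E(\ka a_1,\ka a_2)$ and letting $\ka\to1$ gives \eqref{eq:stab}.

For the construction, note that \eqref{eq:stab} says that $E(2\tau,3\tau)\subset E(b_1,b_2)$. So we may assume that
$$
1/a_1+1/a_2=1,\qquad a_1\le2\le a_2,\qquad(b_1,b_2)=(2,3),\qquad N=1.
$$
Fix $0<\ka<1<\nu$ and put $E':=\intt E(\ka a_1,\ka a_2)$. It is enough to embed $E'\times\C$ in $E(2\nu,3\nu)\times\C$.
We will embed thin slices of $E'$ one at a time, and use the factor $\C$ to keep them apart.

\medskip\noindent{\bf Step 1.} {\it The slices.}

Write $(x,y)$ for $(p_1,p_2)$. On $U:=\{x\le\ka,\ y>x\}\subset\C^2$ use the coordinates
$$
\eta:=\frac{y-x}{1-x},\qquad\theta:=\theta_2,\qquad\zeta:=e^{2\pi i\theta_2}z_1 .
$$
They identify $U$ with $(0,\infty)\times\R/\Z\times E(\ka)$, and
\begin{equation}\label{eq:U}
x\,d\theta_1+y\,d\theta_2=x\,d(\theta_1+\theta_2)+(1-x)\,\eta\,d\theta .
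\end{equation}
This is a primitive of the form used in Lemma~\ref{le:cubic}, with $\al=\eta\,d\theta$.
For $1\le r\le a_2+1$, let $U_r\subset U$ be the slice $|\eta-r|\le1/4$.

We have $\min(x,y)<\ka$ on $E'$, so $E'\cap\{y>x\}\subset U$, and there $\eta<a_2$.
The sets $E'\cap\{y\le x\}$ and $U\cap\{\eta\le3\}$ lie over the triangles with vertices $(0,0),(1,1),(a_1,0)$ and
$(0,0),(1,1),(0,3)$. Both are therefore contained in $E(2,3)$.

\medskip\noindent{\bf Step 2.} {\it There is a smooth family of exact embeddings $\iota_r:U_r\to E(2\nu,3\nu)$,
$1\le r\le a_2+1$, such that $\iota_r$ is the inclusion for $r\le5/4$.}

Let $C_t$ be the zero set of $f_t:=z_1z_2+t(1+z_1^2+z_2^3)$, with the primitive $\al=d^c\psi|_{C_t}$.
On the axis $\{z_1=0\}\subset C_0$ we have $\al=m_2\,d\theta_2$, where $m_2$ increases from $0$ to $3$.
Let $j^0:[3/4,9/4]\times\R/\Z\to C_0$ be the inverse of $(m_2,\theta_2)$ on this axis.
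For small $t$, the curve $C_t$ is a graph over a neighborhood of the image of $j^0$. So, for some $t_0>0$, Moser's argument extends $j^0$
to a smooth family of embeddings $j^t$ into $C_t$, $0\le t\le t_0$, with $(j^t)^*\al-\eta\,d\theta$ exact.

For small $t>0$, the curve $C_t$ is a double cover of the $z_2$-line, branched at the zeros of $z_2^2-4t^2(1+z_2^3)$.
These are three distinct points, close to $2t$, $-2t$ and $1/(4t^2)$. Hence, if $t_0$ is small, $C_{t_0}$ is a smooth punctured torus.
The core of the annulus $j^{t_0}$ lifts a loop that encloses exactly two of the branch points, so it does not separate $C_{t_0}$.
Choose a closed compactly supported $1$-form $\beta$ on $C_{t_0}$ with integral $1$ over this core. Let $\Phi^s$ be the flow of the
vector field $Z$ defined by $\iota_Zd\al=\beta$. Then $(\Phi^s)^*\al-\al-s\beta$ is exact.

Choose smooth functions $t(r)\in[0,t_0]$ and $s(r)$ on $[1,a_2+1]$ such that
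$$
t(r)=0\ \ (r\le\tfrac32),\qquad t(r)=t_0\ \ (r\ge\tfrac74),\qquad s(r)=0\ \ (r\le\tfrac74),
$$
and $1\le r-s(r)\le2$ for all $r$. For $|\eta-r|\le1/4$ put
$$
j_r(\eta,\theta):=\Phi^{s(r)}\bigl(j^{t(r)}(\eta-s(r),\theta)\bigr),
$$
where $\Phi^0$ means the identity. This is a smooth family of embedded annuli in the regular parts of the curves $C_{t(r)}$.
We have $j_r^*\al=\eta\,d\theta+dv_r$ for a smooth family of functions $v_r$ that vanish for $r\le3/2$.
By \eqref{eq:U}, by (F2) applied to $(1-x)v_r$, and by Lemma~\ref{le:cubic}, we get a smooth family of exact embeddings $\iota_r$.

For $r\le5/4$ we have $f=z_1z_2$, and in the proof of Lemma~\ref{le:cubic} we choose $V_1,V_2$ parallel to the $z_1$-axis.
Then $\Theta((0,z_2),\xi)=(\xi/z_2,z_2)$, so $e_\delta$ is torus equivariant and preserves $\theta_1$ and $\theta_2$.
Every primitive in that proof now has the form $\mu_1d\theta_1+\mu_2d\theta_2$ with torus invariant coefficients.
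For a path of such primitives, the Moser field $Z$ satisfies $d\theta_j(Z)=0$ and $d\mu_j(Z)+\dot\mu_j=0$.
Hence $\iota_r$ preserves both angles and pulls $\la_0$ back to $\la_0$. So it is the inclusion.

\medskip\noindent{\bf Step 3.} {\it Assembling the slices.}

This step is a form of the lifting used in symplectic folding; compare \cite{G,Hi}.
Let $\chi$ be a smooth nondecreasing function that vanishes near $0$ and has $\chi(\eta)=\eta$ for $\eta\ge1/2$.
Define a smooth torus invariant function $F$ on $E'$ by $F=\chi(\eta)$ where $y>x$, and $F=0$ elsewhere.
Give $\R^2$ the coordinates $(r,v)$ and the primitive $-v\,dr$. The Hamiltonian flow of $F$ preserves $E'$, so with a suitable sign
the time one flow of $\pm vF$ is a symplectomorphism
$$
E'\times(-\tfrac14,\tfrac14)\times\R\ \longrightarrow\ W:=\{(z,r,v)\in E'\times\R^2:\ |r-F(z)|<\tfrac14\}.
$$
Its domain is symplectomorphic to $E'\times\C$.

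If $(z,r,v)\in W$ and $r\ge1$, then $r\le a_2+1$ and $z\in U_r$, and we put $I(z,r):=\iota_r(z)$.
If $r\le1$, then $z\in E(2,3)$ by Step~1, and we put $I(z,r):=z$. By Step~2 the map $I$ is smooth. Since each $\iota_r$ is exact,
there are smooth functions $g(z,r)$ and $K(z,r)$ with $I^*\la_0=\la_0+dg+K\,dr$. The map
$$
W\to E(2\nu,3\nu)\times\R^2,\qquad(z,r,v)\mapsto\bigl(I(z,r),\ r,\ v+K(z,r)\bigr)
$$
is injective, and it pulls $\la_0-v\,dr$ back to $\la_0-v\,dr+dg$. It is therefore a symplectic embedding. \qed

\end{document}
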